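# Quantitative coarse-graining and cutoff for the zero-range process

Claude

*Autonomous unpublished manuscript*

**Abstract.** The zero-range process with unit rate is a basic conservative particle system, and establishing its cutoff on lattices and tori of dimension $d\ge2$ is an open problem listed by Salez. We solve this problem at every fixed positive density. Following the coarse-graining strategy of Hilder and Sharma, we close the equation for the particle density by a conditional expectation and control the error by the dissipation of entropy. The resulting *effective dynamics* approximates the process on every symmetric network and from every initial configuration. We deduce cutoff whenever the hitting time of the underlying walk dominates its relaxation time by more than a squared logarithm, which covers $d\ge3$, hypercubes and expanders. In dimension two, the draining of a pile and diffusive relaxation contribute at the same order. On the torus of side $N$ at density $\rho$, cutoff occurs at time $\big(\rho(2+\rho)/\pi+(1+\rho)^2/\pi^2\big)N^2\log N$.

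## 1 Introduction

Many large Markov chains stay far from equilibrium until a deterministic time and then equilibrate abruptly. This is called cutoff. For conservative particle systems one expects this time to be determined by a few slow variables, and the difficulty is to justify the reduction in total variation.

We consider the zero-range process with unit rate, in which every occupied site emits particles at rate one. Morris [Mor06] found the order of its spectral gap on tori, and Hermon and Salez [HeS19] compared this gap with that of one particle on general networks. Cutoff was proved on the complete graph by Merle and Salez [MS19], and extended there to bounded monotone rates in [HeS20]. On the segment the process is equivalent to the exclusion process, treated by Lacoin [Lac16]. Salez lists cutoff in dimension $d\ge2$ as open for both processes [Sal25, Problems 2.5 and 2.6]. The exclusion problem has since been solved by Hermon, Kozma and Salez [HKS26]. The zero-range process poses two further difficulties: its mean occupations do not solve a closed equation, and a single site can hold a positive fraction of all particles.

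Our starting point is the work of Hilder and Sharma [HiS22], which builds on [LL10]. They replace the rates of a coarse-grained chain by their stationary conditional expectations. They bound the error by a Fisher information on the level sets of the coarse-graining map, and the time integral of this information is at most the initial relative entropy. We use this mechanism to solve the zero-range problem.

### 1.1 Zero-range process and effective dynamics

Let $S$ be a set of $V$ sites, let $P$ be a symmetric irreducible stochastic matrix on $S$, and put $\Delta=P-I$. The process lives on $\Omega_n=\{\eta\in\mathbb N_0^S:\sum_x\eta(x)=n\}$ and has generator
$$\mathcal Lf(\eta)=\sum_{x,y}P(x,y)\mathbf 1_{\{\eta(x)>0\}}\big[f(\eta-\delta_x+\delta_y)-f(\eta)\big].$$
The uniform measure $\nu$ on $\Omega_n$ is reversible, and $\rho=n/V$ is the density. On the torus $(\mathbb Z/N\mathbb Z)^d$ and the box $\{1,\dots,N\}^d$ we take $P(x,y)=1/(2d)$ for neighbours. Jumps out of the box are suppressed.

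The exact equation $\partial_t\mathbb E\eta_t=\Delta\,\mathbb P(\eta_t(\cdot)>0)$ is not closed. For $B\subset S$ with $|B|\ge2$, consider the coarse-graining map $\eta\mapsto\eta(B)=\sum_{x\in B}\eta(x)$. The stationary conditional expectation of the emission rate at $x\in B$ is
$$\Phi_B(\eta):=\nu\big(\eta(x)>0\mid\eta(B)\big)=\frac{\eta(B)}{\eta(B)+|B|-1}.$$
Letting $B$ be large suggests the *effective dynamics*
$$\partial_tu_t=\Delta\Phi(u_t),\qquad u_0=\eta_0,\qquad \Phi(u)=\frac{u}{1+u}.\tag{1.1}$$
We keep this equation on the discrete set $S$, because the rate at which a pile drains depends on the microscopic geometry. The question is then:

*Is (1.1) accurate enough, even in the presence of macroscopic piles, to determine the mixing time?*

### 1.2 Main results, novelty and outline

Let $t_{\rm mix}(\eta_0,\alpha)$ be the first time at which the law of the process started from $\eta_0$ is within total-variation distance $\alpha\in(0,1)$ of $\nu$. Let $t_{\rm mix}(\alpha)$ be its maximum over $\eta_0$. For the walk with generator $\Delta$, let $t_{\rm rel}$ be the inverse spectral gap, and let $t_{\rm hit}$ be the largest mean hitting time of a site from a uniform start. Define
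$$T_1=\Big(\rho+\frac{\rho^2}2\Big)t_{\rm hit},\qquad T_2=\frac{(1+\rho)^2}{2}\,t_{\rm rel}\log V.$$

Theorem 3.1 shows that $\eta_t$ follows (1.1) with polynomially small error on the time scale $t_{\rm hit}$, with no assumption on the geometry. Theorem 4.1 gives $t_{\rm mix}(\alpha)\sim T_1$ whenever $t_{\rm rel}\log^2V=o(t_{\rm hit})$. Theorem 5.1 treats two dimensions, where this condition fails. Together they show that on tori and boxes of every dimension $d\ge2$,
$$t_{\rm mix}(\alpha)=(1+o(1))(T_1+T_2)\qquad\text{for all }\alpha\in(0,1).$$
On the torus, with $g_d$ the expected number of visits to the origin of simple random walk on $\mathbb Z^d$, this reads
$$t_{\rm mix}(\alpha)\sim\begin{cases}\Big(\dfrac{\rho(2+\rho)}{\pi}+\dfrac{(1+\rho)^2}{\pi^2}\Big)N^2\log N,&d=2,\\[2mm] g_d\,(\rho+\rho^2/2)\,N^d,&d\ge3.\end{cases}$$

**Novelty.** To our knowledge, these are the first cutoff results for this process outside the mean-field and one-dimensional geometries. The draining mechanism and the factor $\rho+\rho^2/2$ were found on the complete graph in [MS19]. Block estimates, negative Sobolev norms and two-scale decompositions of entropy are established tools [GPV88, LY93, GOVW09]. Our additions are an error estimate that is uniform over networks and configurations, a sharp analysis of (1.1), and entropy inequalities that need no bound on individual occupation numbers beyond what this estimate provides.

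**Outline.** Section 2 fixes notation and bounds the closure error. Section 3 contains the general error estimate. Sections 4 and 5 prove cutoff under scale-separation and in two dimensions, and Section 6 discusses the scope of the results. Appendix A proves an entropy inequality for $\nu$.

## 2 Setup and preliminaries

### 2.1 Notation and standard inequalities

Throughout, $\rho$ stays in a fixed compact subset of $(0,\infty)$ and $V$ is large. The constants $C,c>0$ depend only on this subset. We put $\beta=1+\rho$ and $\varepsilon=t_{\rm rel}/t_{\rm hit}$.

For functions on $S$, the inner product and $\|\cdot\|_2$ refer to counting measure, and $\bar\varphi=V^{-1}\sum_x\varphi(x)$. Let $\mathcal E(\varphi)=\langle\varphi,-\Delta\varphi\rangle$. Let $G$ be the inverse of $-\Delta$ on mean-zero functions, with $G1=0$, and let $g=\max_xG(x,x)$. Then $t_{\rm hit}=Vg$ [AF02, Chapter 2]. By the spectral theorem, $|G(x,y)|\le g$, $g\ge1/4$ and $t_{\rm rel}\le\operatorname{tr}G\le t_{\rm hit}$.

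We measure density profiles in the seminorm
$$\|u\|_*^2=\frac{\langle u,Gu\rangle}{gV^2}.$$
It vanishes on constants and satisfies $\|u\|_*\le\overline{|u|}$. The Poincaré and Cauchy–Schwarz inequalities give
$$\|\varphi-\bar\varphi\|_2^2\le t_{\rm rel}\mathcal E(\varphi),\quad \|\varphi-\bar\varphi\|_\infty^2\le g\mathcal E(\varphi),\quad |\langle u-\bar u,\varphi\rangle|\le V\|u\|_*\sqrt{g\mathcal E(\varphi)}.\tag{2.1}$$
Under $\nu$ the occupations are exchangeable with variance $\rho\beta(V-1)/(V+1)$. Hence
$$\nu(\langle\varphi,\eta\rangle^2)\le\rho\beta\|\varphi\|_2^2\ \text{ if }\bar\varphi=0,\qquad\nu(\|\eta\|_*^2)\le\rho\beta/V.\tag{2.2}$$

For a positive weight $m$ on a finite set, define
$$\operatorname{Var}_m\psi=\min_c\sum m(\psi-c)^2,\qquad\operatorname{Ent}_mf=\inf_{c>0}\sum m\big(f\log(f/c)-f+c\big).$$
For $\psi\ge0$ we have the standard bounds
$$\operatorname{Var}_m\psi\le\operatorname{Ent}_m\psi^2\le C\log\Big(\frac{\sum m}{\min m}\Big)\operatorname{Var}_m\psi,\tag{2.3}$$
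the second of which follows from [DS96, Theorem A.1].

Let $\mu$ be a probability measure on $\Omega_n$, and let $\mathscr H(\mu)$ be its relative entropy with respect to $\nu$. For $\zeta\in\Omega_{n-1}$ put $\psi_\zeta(x)=\sqrt{\mu(\zeta+\delta_x)}$. Singling out the moving particle, as in [HeS19], we write the Dirichlet form of $\sqrt{d\mu/d\nu}$ as
$$\mathscr R(\mu)=\sum_{\zeta\in\Omega_{n-1}}\mathcal E(\psi_\zeta).$$
We call it the Fisher information. The law $\mu_t$ of $\eta_t$ satisfies
$$\partial_t\mathscr H(\mu_t)\le-4\mathscr R(\mu_t),\qquad\mathscr H(\mu_t)\le\log|\Omega_n|\le n+V.\tag{2.4}$$
We also use the exponential counterpart of this dissipation bound, the Feynman–Kac inequality [KL99, Appendix 1, Section 7]. For bounded $W_s$,
$$\log\mathbb E_\nu\exp\int_0^tW_s(\eta_s)\,ds\le\int_0^t\sup_\mu\{\mu(W_s)-\mathscr R(\mu)\}\,ds.\tag{2.5}$$

### 2.2 Coarse-grained and effective rates

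The next lemma takes the place of the conditional log-Sobolev and Pinsker inequalities in [HiS22]. Its constant does not depend on the number of particles in $B$.

**Lemma 2.1.** *For $x\in B\subset S$ with $|B|\ge2$, and every $\mu$,*
$$\big|\mu(\mathbf 1_{\{\eta(x)>0\}}-\Phi_B)\big|\le2\Big(\sum_\zeta\max_{y\in B}\big(\psi_\zeta(x)-\psi_\zeta(y)\big)^2\Big)^{1/2}.$$

*Proof.* The weights $q_\zeta(y)=(\zeta(y)+1)/(\zeta(B)+|B|)$ sum to one over $y\in B$. Substituting $\eta=\zeta+\delta_x$ and $\eta=\zeta+\delta_y$ gives
$$\mu(\eta(x)>0)=\sum_\zeta\psi_\zeta(x)^2,\qquad\mu(\Phi_B)=\sum_\zeta\sum_{y\in B}q_\zeta(y)\psi_\zeta(y)^2.\tag{2.6}$$
Both quantities are at most one, so $\sum_{\zeta,y}q_\zeta(y)(\psi_\zeta(x)+\psi_\zeta(y))^2\le4$. Subtract the two identities and apply Cauchy–Schwarz. ∎

For the effective dynamics we write $v=1+u$ and $a=1/v$, so that $\partial_tv=-\Delta a$. This system is cooperative, and therefore positive solutions obey the comparison principle. In particular solutions are global and $\min v_t$ is nondecreasing. We also have $\bar v_t=\beta$. Since $\partial_t\sum_x\log v_t(x)=\mathcal E(a_t)$ and $0\le\sum_x\log v_t(x)\le n$,
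$$\int_0^\infty\mathcal E(a_t)\,dt\le n.\tag{2.7}$$

## 3 General error estimate

**Theorem 3.1.** *For every symmetric irreducible $P$, every $\eta_0\in\Omega_n$ and every $t\ge0$,*
$$\mathbb P_{\eta_0}\Big(\|\eta_t-u_t\|_*^2>CV^{-1/8}(1+t/t_{\rm hit})\Big)\le2e^{-V^{3/8}}.$$

For comparison, a pile of all $n$ particles at a site maximising $G(x,x)$ has seminorm $\rho$. The proof rests on a static bound for
$$W_a(\eta)=\sum_x\Big[2-a(x)(1+\eta(x))-a(x)^{-1}\mathbf 1_{\{\eta(x)=0\}}\Big].$$

**Lemma 3.2.** *For every $a:S\to(0,1]$ and every $\mu$,*
$$\mu(W_a)\le CV^{7/8}\big(1+g\mathscr R(\mu)+g\mathcal E(a)\big).$$

*Proof.* We apply Lemma 2.1 to a random set. Let $k=\lceil V^{1/8}\rceil$ and $s=gk^3$. Choose $X_0$ uniformly in $S$ and, given $X_0$, choose $X_1,\dots,X_k$ independently with law $e^{s\Delta}(X_0,\cdot)$. The pair $(X_1,X_2)$ has law $V^{-1}e^{2s\Delta}$. Thus
$$\mathbf E\big(\varphi(X_1)-\varphi(X_2)\big)^2\le\frac{4s}V\mathcal E(\varphi),\qquad\mathbf P(X_1=X_2)\le\frac1V+\frac g{2s},\tag{3.1}$$
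where we applied $1-e^{-z}\le z$ and $e^{-z}\le1/z$ to the nonzero eigenvalues. Hence the $k$ points are distinct outside an event of probability $C/k$.

Put $w(x)=\mu(1+\eta(x))$, $\hat w=k^{-1}\sum_{i=1}^kw(X_i)$ and $p=\mu(\eta(X_1)=0)$. Then $\mathbf E\hat w=\beta$, and $\mu(W_a)=V\,\mathbf E\,\Xi$ for
$$\Xi=2-\frac1k\sum_{i=1}^ka(X_i)w(X_i)-\frac p{a(X_1)}\le2.$$
Define
$$\omega=\max_{1\le i\le k}|a(X_i)-a(X_1)|,\qquad\kappa^2=\sum_\zeta\max_{1\le i\le k}\big(\psi_\zeta(X_i)-\psi_\zeta(X_1)\big)^2.$$
Suppose that the points are distinct, and let $B$ be the set they form. Lemma 2.1 and Jensen's inequality give
$$p\ge\mu\Big(\frac{k-1}{\eta(B)+k-1}\Big)-2\kappa\ge\frac{k-1}{k\hat w}-2\kappa.$$
By the arithmetic–geometric mean inequality and $\sqrt z\ge\min(z,1)$,
$$\Xi\le\hat w\omega+2-2\sqrt{\hat wp}\le\frac2k+\hat w(\omega+4\kappa).$$
Since also $\Xi\le2$, we obtain $\Xi\le2/k+\sqrt{2\hat w(\omega+4\kappa)}$. Taking expectations and using Cauchy–Schwarz and (3.1),
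$$\mathbf E\,\Xi\le\frac Ck+C\big(\mathbf E\omega^2+\mathbf E\kappa^2\big)^{1/4}\le\frac Ck+CkV^{-1/4}\big(g\mathcal E(a)+g\mathscr R(\mu)\big)^{1/4}.$$
The claim follows from $z^{1/4}\le1+z$. ∎

*Proof of Theorem 3.1.* Let $e=\eta-u_t$ and $Z_t(\eta)=\langle e,Ge\rangle-\sum_xG(x,x)\eta(x)$. A jump from $x$ to $y$ changes $Z_t$ by
$$J_{xy}=2\big(Ge(y)-Ge(x)\big)+2\big(G(x,x)-G(x,y)\big).$$
As $\bar e=0$, we have $\sum_yP(x,y)J_{xy}=-2e(x)+2(1-1/V)$ and $\partial_tZ_t=2\langle e,\Phi(u_t)\rangle$. Therefore
$$(\partial_t+\mathcal L)Z_t\le2\sum_x\Big[e(x)\Phi(u_t(x))-\mathbf 1_{\{\eta(x)>0\}}(e(x)-1)\Big]=2W_{a_t}(\eta).$$
With $\mathcal M$ the Dynkin martingale of $Z_t(\eta_t)$, it follows that
$$gV^2\|\eta_t-u_t\|_*^2\le gn+2\int_0^tW_{a_s}(\eta_s)\,ds+\mathcal M_t.\tag{3.2}$$

Let $K=CgV^{7/8}$, with $C$ from Lemma 3.2. That lemma, (2.5), (2.7) and $\mathbb P_{\eta_0}\le|\Omega_n|\mathbb P_\nu$ give
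$$\log\mathbb E_{\eta_0}\exp\Big(K^{-1}\int_0^tW_{a_s}(\eta_s)\,ds\Big)\le t/g+2n+V.$$
So the integral in (3.2) is at most $CgV^{15/8}(1+t/t_{\rm hit})$, except with probability $e^{-V}$.

For the martingale, note that $|J_{xy}|\le CgV$ and
$$\sum_{x,y}P(x,y)J_{xy}^2\le16\langle e,Ge\rangle+16\operatorname{tr}G\le CgV^2.$$
The exponential martingale inequality then gives $\log\mathbb E\exp\big(\mathcal M_t/(gV^{3/2})\big)\le Ct/t_{\rm hit}$. Thus $\mathcal M_t\le gV^{3/2}(V^{3/8}+Ct/t_{\rm hit})$, except with probability $e^{-V^{3/8}}$. Insert both bounds into (3.2). ∎

## 4 Cutoff with scale-separation

Put $h=(\log V)^{-7}$, and define
$$\mathcal G=\{\eta\in\Omega_n:\|\eta\|_*\le h\},\qquad\tau(\eta_0)=\inf\{t\ge0:\|u_t\|_*\le h/2\}.$$
The time $\tau$ depends only on the effective dynamics.

**Theorem 4.1.** *Consider a sequence of networks with $t_{\rm rel}\log^2V=o(t_{\rm hit})$, and fix $\alpha\in(0,1)$. For large $V$ and all $\eta_0\in\Omega_n$,*
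$$\tau(\eta_0)\le t_{\rm mix}(\eta_0,\alpha)\le\tau(\eta_0)+C(t_{\rm rel}+h\,t_{\rm hit})\log^2V.$$
*Moreover $\max_{\eta_0}\tau(\eta_0)=(1+o(1))T_1$, and hence $t_{\rm mix}(\alpha)=(1+o(1))T_1$.*

*Remark 4.2.* Since $t_{\rm hit}\ge V/4$, it suffices that $t_{\rm rel}=o(V/\log^2V)$. This holds on hypercubes, on regular expanders, and on tori and boxes with $d\ge3$, where $t_{\rm rel}\asymp N^2$. On these tori $g\to g_d$ [AF02, Chapter 13]. On the complete graph $g\to1$, and we recover the worst-case result of [MS19].

### 4.1 Relaxation of the effective dynamics

The results of this subsection hold for every $P$. Suppose that $\bar b=0$ and $g\mathcal E(b)=1$. Then (2.1) and the inequality $\sqrt{1-z}\ge1-z/2-z^2/2$, valid for $z\le1$, imply
$$|b|\le1,\qquad\overline{b^2}\le\varepsilon,\qquad\overline{\sqrt{1-\theta b}}\ge1-\theta^2\varepsilon/2\quad(0\le\theta\le1).\tag{4.1}$$

**Lemma 4.3.** *The function $t\mapsto\|u_t\|_*$ is nonincreasing, and for every $\eta_0$,*
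$$\tau(\eta_0)\le T_1+Ct_{\rm rel}\big(\log(1/\varepsilon)+\log\log V\big).$$

*Proof.* Let $w=\|v_t\|_*=\|u_t\|_*\le\rho$. From $\partial_t\langle v,Gv\rangle=2\langle v-\beta,a\rangle$ we get
$$-t_{\rm hit}\,w\dot w=\beta\bar a-1,$$
which is nonnegative by Jensen's inequality. If $w>0$, then $b=Gv/(t_{\rm hit}w)$ satisfies $\bar b=0$, $g\mathcal E(b)=1$ and $\overline{vb}=w$. By Cauchy–Schwarz and (4.1),
$$\bar a\,(\beta-\theta w)=\bar a\ \overline{v(1-\theta b)}\ge\Big(\overline{\sqrt{1-\theta b}}\Big)^2\ge1-\theta^2\varepsilon.$$
Consequently, for all $\theta\in[0,1]$,
$$-t_{\rm hit}\,w\dot w\ge\frac{\theta w-\theta^2\varepsilon\beta}{\beta-\theta w}.$$
While $w>2\varepsilon\beta$, take $\theta=1$. This phase, if present, lasts at most
$$t_{\rm hit}\int_{2\varepsilon\beta}^\rho(\beta-w)\Big(1+\frac{\varepsilon\beta}{w-\varepsilon\beta}\Big)dw\le T_1+\beta^2t_{\rm rel}\log(1/\varepsilon).$$
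Afterwards take $\theta=w/(2\varepsilon\beta)$, which gives $\dot w\le-w/(4\beta^2t_{\rm rel})$. A further time $Ct_{\rm rel}\log\log V$ therefore brings $w$ below $h/2$. ∎

Next we show that a single pile attains the time $T_1$. Fix a site $o$ with $G(o,o)=g$, and put
$$b=\frac{G(\cdot,o)}g,\qquad r_t=\sqrt{1+2t/t_{\rm hit}},\qquad\tilde v_t=r_t+(\beta-r_t)V\delta_o.$$
Then $b$ satisfies (4.1), $b(o)=1$ and $r_{T_1}=\beta$. For $t\le T_1$ we have $\|\tilde v_t\|_*=\beta-r_t$.

**Lemma 4.4.** *If $\eta_0=n\delta_o$, then for $t\le T_1$,*
$$\frac{t_{\rm hit}}2\|v_t-\tilde v_t\|_*^2+\int_0^tD_s\,ds\le\varepsilon t,\qquad D:=\overline{\Big(\sqrt{v(1-b)/r}-\sqrt{r/v}\Big)^2}.$$

*Proof.* The difference $v-\tilde v$ has mean zero and vanishes initially. Since $G\partial_tv=a-\bar a$ and $G\partial_t\tilde v=-b/r$,
$$\frac{t_{\rm hit}}2\,\partial_t\|v-\tilde v\|_*^2=\overline{(v-\tilde v)\big(a-(1-b)/r\big)}.$$
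Now $\overline{va}=1$, $\overline{\tilde v(1-b)}=r$ and $\tilde v\ge r$. The right side is thus at most
$$2-\overline{v(1-b)/r}-\overline{r/v}=2-2\,\overline{\sqrt{1-b}}-D\le\varepsilon-D.\qquad∎$$

Theorem 3.1 and the monotonicity in Lemma 4.3 also give, on any network,
$$\mu_t(\mathcal G^c)\le2e^{-V^{3/8}}\qquad\text{for }\tau(\eta_0)\le t\le t_{\rm hit}\log V.\tag{4.2}$$

### 4.2 From a flat profile to equilibrium

Call $\zeta\in\Omega_{n-1}$ *good* if $\zeta+\delta_x\in\mathcal G$ for some $x$, and *bad* otherwise. A good $\zeta$ has $\|\zeta\|_*\le h+1/V\le2h$.

**Lemma 4.5.** *On any network, every good $\zeta$ and every $\psi:S\to\mathbb R$ satisfy*
$$\operatorname{Var}_{\zeta+1}\psi\le C(t_{\rm rel}+h\,t_{\rm hit})\,\mathcal E(\psi).\tag{4.3}$$
*Moreover, every $\mu$ satisfies*
$$\mathscr H(\mu)\le C(t_{\rm rel}+h\,t_{\rm hit})\log V\ \mathscr R(\mu)+V^2\mu(\mathcal G^c).\tag{4.4}$$

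*Proof.* Let $\varphi=\psi-\bar\psi$. By (2.1), $\mathcal E(\varphi^2)\le4\|\varphi\|_\infty^2\mathcal E(\psi)\le4g\mathcal E(\psi)^2$. Using (2.1) again,
$$\operatorname{Var}_{\zeta+1}\psi\le\beta\|\varphi\|_2^2+\langle\zeta-\bar\zeta,\varphi^2\rangle\le\big(\beta t_{\rm rel}+2t_{\rm hit}\|\zeta\|_*\big)\mathcal E(\psi).$$
This proves (4.3). By Proposition A.1, $\mathscr H(\mu)\le C\sum_\zeta\operatorname{Ent}_{\zeta+1}\psi_\zeta^2$. For good $\zeta$ we use (2.3) and (4.3). For the remaining terms, (2.3) gives
$$\sum_{\zeta\text{ bad}}\operatorname{Ent}_{\zeta+1}\psi_\zeta^2\le C\log V\sum_{\zeta\text{ bad}}\sum_x(\zeta(x)+1)\mu(\zeta+\delta_x)\le Cn\log V\,\mu(\mathcal G^c).\tag{4.5}$$
This proves (4.4). ∎

*Proof of Theorem 4.1.* Lemma 4.3 gives $\tau(\eta_0)\le(1+o(1))T_1$ for all $\eta_0$. For $\eta_0=n\delta_o$ and $t\le T_1$, Lemma 4.4 gives $\|u_t\|_*\ge\beta-r_t-C\sqrt\varepsilon$. Hence $\tau(n\delta_o)\ge(1-o(1))T_1$.

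If $t<\tau(\eta_0)$, then $\|\eta_t\|_*\ge h/4$ with probability $1-o(1)$, by Theorem 3.1. By (2.2), this event has $\nu$-probability $o(1)$. This proves the lower bound.

Let $K$ be the coefficient of $\mathscr R$ in (4.4), so that $K\log V=o(t_{\rm hit})$. By (2.4), (4.2), (4.4) and Gronwall's inequality,
$$\mathscr H(\mu_{\tau+K\log V})\le(n+V)V^{-4}+2V^2e^{-V^{3/8}}\to0.$$
Pinsker's inequality gives the upper bound. ∎

## 5 Cutoff in two dimensions

In this section $S$ is the two-dimensional torus or box of side $N$, so $V=N^2$. We write $\lambda=1/(\beta^2t_{\rm rel})$, so that $T_2=(\log V)/(2\lambda)$.

**Theorem 5.1.** *For every $\alpha\in(0,1)$, $t_{\rm mix}(\alpha)=(1+o(1))(T_1+T_2)$. On the torus,*
$$T_1+T_2\sim\Big(\frac{\rho(2+\rho)}\pi+\frac{(1+\rho)^2}{\pi^2}\Big)N^2\log N,$$
*and on the box the constant is four times larger.*

We use classical facts about planar random walk (see [LaL10, LP17]). On the torus,
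$$t_{\rm rel}\sim\frac{N^2}{\pi^2},\qquad G(x,y)=\frac2\pi\log\frac N{1+|x-y|}+O(1).$$
The walk on the box is obtained by folding the torus of side $2N$, so its Green function is a sum over four images. Thus on the box $t_{\rm rel}\sim4N^2/\pi^2$, $g\sim(8/\pi)\log N$, and $o$ lies at bounded distance from a corner. These facts give the stated constants. In both geometries $\varepsilon\asymp1/\log V$, $T_1\asymp T_2\asymp V\log V$, and
$$-C\le G(x,y)\le C\log\frac{4N}{1+|x-y|}.\tag{5.1}$$

Given $\ell$, we partition $S$ into $M\asymp V/\ell^2$ rectangles $B$ with sides in $[\ell,2\ell]$. Effective resistances inside such a rectangle are at most $C\log V$, so
$$\sum_B(\operatorname{osc}_B\psi)^2\le C\log V\ \mathcal E(\psi).\tag{5.2}$$
We use the coarse-graining map $\xi(\eta)=(\eta(B))_B$. Write $\hat\mu,\hat\nu$ for the images of $\mu,\nu$ under $\xi$, and put $\rho_B=\eta(B)/|B|$. Let $\mathsf s(z)=(1+z)\log(1+z)-z\log z$. Stirling's formula gives $\log\binom{j+k-1}j=k\,\mathsf s(j/k)+O(\log V)$ for $j\le n$ and $k\le V$. Therefore
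$$-\log\hat\nu(\xi(\eta))=\sum_B|B|\,I(\rho_B)+O(M\log V),\tag{5.3}$$
where $I(z)=\mathsf s(\rho)+\mathsf s'(\rho)(z-\rho)-\mathsf s(z)$. This function is strictly convex, with $I''(\rho)=1/(\rho\beta)$ and $I(z)\ge c(z-\rho)^2/(1+z)$.

### 5.1 Upper bound

We need two refinements of (4.4). One has the sharp constant, at the price of an additive error. The other removes the entropy that this error leaves behind.

**Proposition 5.2.** *Uniformly in $\mu$,*
$$\mathscr H(\mu)\le CV\log\log V\ \mathscr R(\mu)+V^3\mu(\mathcal G^c),\tag{5.4}$$
$$\mathscr H(\mu)\le(2+o(1))\lambda^{-1}\mathscr R(\mu)+C\log^5V+V^3\mu(\mathcal G^c).\tag{5.5}$$

*Proof.* Take $\ell=\lfloor N/\log^2N\rfloor$, so that $M\asymp\log^4V$.

*Step 1: block densities.* Let $\eta$ have $n$ or $n-1$ particles, with $\|\eta\|_*\le2h$. Choose $0\le\varphi_-\le\mathbf 1_B\le\varphi_+\le1$ by linear interpolation across layers of width $\ell/\log V$. Then $\sum(\varphi_+-\varphi_-)=o(|B|)$ and $\mathcal E(\varphi_\pm)\le C\log V$. By (2.1),
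$$|\langle\eta-\bar\eta,\varphi_\pm\rangle|\le CVh\log V=o(|B|).$$
Since $\eta\ge0$, it follows that $\rho_B=\rho+o(1)$, uniformly in $B$ and $\eta$.

*Step 2: proof of (5.4).* Let $\zeta$ be good and $m=\zeta+1$, so that $m(B)\asymp\ell^2$. For $\psi\ge0$, (2.3) and (5.2) give
$$\sum_B\operatorname{Ent}_{m|_B}\psi^2\le C\ell^2\log^2V\ \mathcal E(\psi)=o(V)\,\mathcal E(\psi).\tag{5.6}$$
By the chain rule, $\operatorname{Ent}_m\psi^2$ exceeds the left side by $\operatorname{Ent}_{\hat m}\hat\psi^2$. Here $\hat m(B)=m(B)$, and $\hat\psi(B)^2$ is the $m$-average of $\psi^2$ on $B$. The triangle inequality in $L^2(B,m)$ gives $\operatorname{Var}_{\hat m}\hat\psi\le\operatorname{Var}_m\psi$. By (2.3) and (4.3), the excess is therefore at most $CV\log M\,\mathcal E(\psi)$. Proposition A.1 and (4.5) now give (5.4).

*Step 3: entropy on the level sets.* On each level set of $\xi$, the measure $\nu$ is a product over blocks of uniform measures. We tensorise the entropy and apply Proposition A.1 in each block, with the outside configuration fixed. This gives
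$$\mathscr H(\mu)-\mathscr H(\hat\mu|\hat\nu)\le8\sum_\zeta\sum_B\Big(1+\frac{\zeta(B)+1}{|B|}\Big)\operatorname{Ent}_{(\zeta+1)|_B}\psi_\zeta^2.$$
By (5.6), the good $\zeta$ contribute $o(V)\mathscr R(\mu)$. By (4.5), the bad $\zeta$ contribute at most $CV^2\log V\,\mu(\mathcal G^c)$.

Put $Q=\sum_B|B|(\rho_B-\rho)^2$. We have $\mathscr H(\hat\mu|\hat\nu)\le\hat\mu(-\log\hat\nu)$ and $-\log\hat\nu\le CV$. Step 1 and (5.3) thus yield
$$\mathscr H(\hat\mu|\hat\nu)\le\frac{1+o(1)}{2\rho\beta}\,\mu(Q\mathbf 1_{\mathcal G})+C\log^5V+CV\mu(\mathcal G^c).\tag{5.7}$$

*Step 4: coarse-grained Fisher information.* Let $z$ be a vector of block occupations with total $n-1$, and put $c_B(z)^2=(z_B+1)/(z_B+|B|)$. For $x\in B$, define nonnegative functions by
$$\Psi_z(x)^2=\sum_{\xi(\zeta)=z}\psi_\zeta(x)^2,\qquad\hat\Psi_z(x)^2=\sum_{\xi(\zeta)=z}\sum_{y\in B}q_\zeta(y)\psi_\zeta(y)^2=c_B(z)^2\hat\mu(z+\delta_B).$$
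The last identity follows as in (2.6). The triangle inequality gives
$$\sum_z\mathcal E(\Psi_z)\le\mathscr R(\mu),\qquad\big(\Psi_z(x)-\hat\Psi_z(x)\big)^2\le\sum_{\xi(\zeta)=z}(\operatorname{osc}_B\psi_\zeta)^2.$$
Write $\operatorname{Var}_1$ for the variance with weight one on $S$. By (2.1) and (5.2),
$$\sum_z\operatorname{Var}_1\hat\Psi_z\le\Big(\sqrt{t_{\rm rel}}+C\ell\sqrt{\log V}\Big)^2\mathscr R(\mu)=(1+o(1))\,t_{\rm rel}\mathscr R(\mu).\tag{5.8}$$

For a lower bound, abbreviate $\hat\mu_B=\hat\mu(z+\delta_B)$ and $\bar c=V^{-1}\sum_B|B|c_B$. Using $2\sqrt{\hat\mu_B\hat\mu_{B'}}\le\hat\mu_B+\hat\mu_{B'}$,
$$\operatorname{Var}_1\hat\Psi_z=\sum_B|B|c_B^2\hat\mu_B-\frac1V\Big(\sum_B|B|c_B\sqrt{\hat\mu_B}\Big)^2\ge\sum_B|B|\,\hat\mu_B\,c_B(c_B-\bar c).$$
After summation over $z$, the right side becomes $\hat\mu(U)$, where
$$U(y)=\sum_{B:\,y_B>0}|B|\,\big[c_B(c_B-\bar c)\big](y-\delta_B)\ge-V.$$
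If $y=\xi(\eta)$ with $\eta\in\mathcal G$, then Step 1 gives $c_{B'}(y-\delta_B)=\sqrt{\Phi(\rho_{B'})}+O(\ell^{-2})$. Since $(\sqrt\Phi)'(\rho)^2=1/(4\rho\beta^3)$, for such $y$ we get
$$U(y)=\frac1{2V}\sum_{B,B'}|B||B'|\Big(\sqrt{\Phi(\rho_B)}-\sqrt{\Phi(\rho_{B'})}\Big)^2+O(M)=\frac{1+o(1)}{4\rho\beta^3}\,Q+O(M).$$
Together with (5.8), this shows that
$$\frac{\mu(Q\mathbf 1_{\mathcal G})}{2\rho\beta}\le(2+o(1))\beta^2t_{\rm rel}\mathscr R(\mu)+CM+CV\mu(\mathcal G^c).$$
Inserting this into (5.7) and adding the entropy on the level sets gives (5.5). ∎

*Proof of the upper bound in Theorem 5.1.* Lemma 4.3 gives $\tau(\eta_0)\le T_1+CV\log\log V$. After this time we combine (2.4), (4.2) and (5.5) with Gronwall's inequality. Before it we use $\mathscr H\le CV$. Uniformly in $\eta_0$ and $0\le s\le2T_2$, we obtain
$$\mathscr H(\mu_{T_1+s})\le V^{1+o(1)}e^{-2\lambda s}+C\log^5V.\tag{5.9}$$
For fixed $\delta\in(0,1)$, the entropy at time $T_1+(1+\delta)T_2$ is therefore at most $C\log^5V$. By (5.4), it is $o(1)$ after a further time $CV(\log\log V)^2=o(T_2)$. Pinsker's inequality concludes. ∎

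### 5.2 Lower bound

We start from $\eta_0=n\delta_o$ and show that the two times add up. We choose an eigenfunction $\phi$ and a reflection $\sigma$ as follows.

- On the torus, take $o=(\lfloor N/4\rfloor,0)$, $\phi(x)=\sin(2\pi x_1/N)$ and $\sigma x=(-x_1,x_2)$.
- On the box, take $o$ near the corner $(1,1)$, $\phi(x)=\cos(\pi(x_1-\frac12)/N)$ and $\sigma x=(N+1-x_1,x_2)$.

In both cases $\Delta\phi=-\phi/t_{\rm rel}$, $\phi\circ\sigma=-\phi$, $\phi(o)\to1$ and $\mathcal E(\phi)\le C$.

**Lemma 5.3.** *Uniformly in $0\le s\le T_2$, we have $\langle\phi,u_{T_1+s}\rangle\ge V^{1-o(1)}e^{-\lambda s}$.*

*Proof.* Fix a small $\delta>0$. By Lemma 4.4, there is a time $t_0\in[(1-2\delta)T_1,(1-\delta)T_1]$ with $D_{t_0}\le\varepsilon/\delta$. In Steps 1 and 2 all functions are evaluated at $t_0$. Note that $c\delta\le\beta-r\le C\delta$.

*Step 1: a lower bound on $v$.* Let $f=(a-1/r)_+$. Where $f>0$ we have $v<r$, and
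$$f\le2\big(\sqrt{r/v}-1\big)\le2\Big|\sqrt{r/v}-\sqrt{v(1-b)/r}\Big|+2|b|.$$
Thus $\bar f\le2\sqrt D+2\sqrt\varepsilon=o(1)$.

Next we use the scaling argument of Bénilan and Crandall [BC81]. For $\kappa\ge1$, the function $t\mapsto\kappa^{-1}v_{\kappa^2t}$ solves the same equation as $v$, with smaller initial data. Comparison and differentiation at $\kappa=1$ give $\partial_tv\le v/(2t)$.

Where $f>0$, it follows that $-\Delta f\le-\Delta a=\partial_tv\le r/(2t_0)$. Elsewhere $-\Delta f\le0$. Since $G+C\ge0$ by (5.1),
$$f(x)-\bar f=\sum_y\big(G(x,y)+C\big)(-\Delta f)(y)\le\frac{CVr}{2t_0}=o(1).$$
We conclude that $\min v\ge r-o(1)$.

*Step 2: the amplitude at time $t_0$.* The function $z=v-\min v\ge0$ satisfies $\bar z\le\beta-r+o(1)$. By (2.1) and Lemma 4.4,
$$\overline{zb}=\overline{vb}=\overline{\tilde vb}+o(1)=\beta-r+o(1).$$
Hence $\overline{z(1-b)}=o(1)$. We also have $1-\phi\le3(1-b)+o(1)$ uniformly on $S$. Indeed, $\phi=1-o(1)$ within distance $N/\log N$ of $o$, and $b=o(1)$ beyond that distance by (5.1). Therefore
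$$\overline{v\phi}=\overline{z\phi}\ge\bar z-o(1)\ge\overline{zb}-o(1)\ge c\delta.$$

*Step 3: reflection.* The antisymmetric function $e=v-v\circ\sigma$ solves $\partial_te=\Delta(ke)$, where $k=a\cdot(a\circ\sigma)$. It vanishes on $\{\phi=0\}$. The only possible neighbour of $x\in\{\phi>0\}$ in $\{\phi<0\}$ is $\sigma x$. So the restriction of $e$ to $\{\phi>0\}$ solves a linear system with nonnegative off-diagonal coefficients. Its initial data are nonnegative, and hence $\phi e\ge0$ at all times.

The amplitude $A_t=\langle\phi,u_t\rangle=\frac12\langle\phi,e_t\rangle$ therefore satisfies, for $t\ge t_0$,
$$\partial_tA_t=-\frac{\langle\phi,ke\rangle}{2t_{\rm rel}}\ge-\frac{A_t}{t_{\rm rel}(\min v_{t_0})^2}\ge-(1+C\delta)\lambda A_t.$$
As $\lambda(T_1+T_2)\le C\log V$, Step 2 gives $A_{T_1+s}\ge c\delta V^{1-C\delta}e^{-\lambda s}$. Since $\delta$ is arbitrary, the lemma follows. ∎

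Theorem 3.1 is too coarse to follow $Y=\langle\phi,\eta\rangle$ down to its equilibrium size $N$. We therefore estimate the closure error again, this time by the entropy that remains.

**Lemma 5.4.** *Let $J$ be a time interval of length at most $t_{\rm rel}$ with left endpoint $t$, and let $k:J\to[-1,1]$ be continuous. Then*
$$\mathbb E\Big|\int_Jk_s\,(\mathcal LY+\lambda Y)(\eta_s)\,ds\Big|\le C\big(\mathscr H(\mu_t)+N\log V\big).$$

*Proof.* Take $\ell=\lfloor\sqrt N\rfloor$, so that $\ell^2\asymp M\asymp N$. As $\bar\phi=0$ and $\Phi'(\rho)=\beta^{-2}$, we have $\mathcal LY+\lambda Y=-(R_1+R_2)/t_{\rm rel}$, where
$$R_1=\sum_B\sum_{x\in B}\phi(x)\big(\mathbf 1_{\{\eta(x)>0\}}-\Phi_B\big),$$
$$R_2=\sum_B\sum_{x\in B}\phi(x)\big(\Phi_B-\Phi(\rho)-\Phi'(\rho)(\eta(x)-\rho)\big).$$

By Lemma 2.1, Cauchy–Schwarz and (5.2), every $\mu$ satisfies
$$|\mu(R_1)|\le C\sqrt{V\ell^2\log V\,\mathscr R(\mu)}\le t_{\rm rel}\mathscr R(\mu)+CN\log V.$$
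Let $X=t_{\rm rel}^{-1}\int_Jk_sR_1(\eta_s)\,ds$. Applying (2.5) with both signs gives $\log\mathbb E_\nu e^{|X|}\le CN\log V$. The law of the path on $J$ has entropy $\mathscr H(\mu_t)$ relative to the stationary path law. The entropy inequality thus gives $\mathbb E|X|\le\mathscr H(\mu_t)+CN\log V$.

For $R_2$ we use $|\Phi_B-\Phi(\rho_B)|\le1/|B|$ and the identity
$$\Phi(z)-\Phi(\rho)-\Phi'(\rho)(z-\rho)=-\frac{(z-\rho)^2}{\beta^2(1+z)}.$$
With $\hat\phi$ the blockwise average of $\phi$, they give
$$|R_2|\le M+C\sum_B|B|\,I(\rho_B)+|\langle\phi-\hat\phi,\eta\rangle|.$$
The map $\xi$ takes at most $(n+1)^M$ values, so (5.3) gives
$$\log\nu\big(e^{\sum_B|B|I(\rho_B)}\big)\le CM\log V.$$
The measure $\nu$ is a product of geometric laws of mean $\rho$, conditioned on an event of probability at least $V^{-C}$. The function $\phi-\hat\phi$ has mean zero and is bounded by $C\ell/N=o(1)$. Hence
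$$\log\nu\big(e^{|\langle\phi-\hat\phi,\eta\rangle|}\big)\le C\ell^2+C\log V.$$
By Hölder's inequality, $\log\nu(e^{c|R_2|})\le CN\log V$. The entropy inequality and the monotonicity of $\mathscr H(\mu_s)$ give $\mu_s(|R_2|)\le C(\mathscr H(\mu_t)+N\log V)$ for $s\in J$. Integrate over $J$. ∎

*Proof of the lower bound in Theorem 5.1.* Fix $\delta\in(0,1/16)$. Let $s_0=T_2/16$ and $s_1=(1-\delta)T_2$, and put $\tilde Y_s=e^{\lambda s}Y(\eta_{T_1+s})$.

By Theorem 3.1 and (2.1), with probability $1-o(1)$,
$$|\langle\phi,\eta_{T_1+s_0}-u_{T_1+s_0}\rangle|\le CV^{15/16}\sqrt{\log V}.$$
Since $e^{\lambda s_0}=V^{1/32}$, Lemma 5.3 gives $\tilde Y_{s_0}\ge V^{1-o(1)}$ with probability $1-o(1)$.

Apply Dynkin's formula to $\tilde Y$ on $[s_0,s_1]$. The predictable quadratic variation of $Y$ grows at rate at most $2\mathcal E(\phi)\le C$. So the martingale part has $L^2$ norm at most $CNe^{\lambda s_1}$. For the drift, split $[s_0,s_1]$ into $O(\log V)$ intervals of length at most $t_{\rm rel}$, and use Lemma 5.4 and (5.9) on each. We obtain
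$$\mathbb E|\tilde Y_{s_1}-\tilde Y_{s_0}|\le V^{o(1)}\max_{s_0\le s\le s_1}e^{\lambda s}\big(Ve^{-2\lambda s}+N\big)\le V^{o(1)}\big(V^{31/32}+V^{1-\delta/2}\big).$$
By Markov's inequality, $\tilde Y_{s_1}\ge V^{1-o(1)}$ with probability $1-o(1)$. On this event $Y(\eta_{T_1+s_1})\ge V^{1/2+\delta/4}$ for large $V$. But $\nu(Y^2)\le CV$ by (2.2). The total-variation distance at time $T_1+(1-\delta)T_2$ therefore tends to one. ∎

## 6 Conclusion and discussion

A conditional-expectation closure, with its error controlled by entropy dissipation, determines the mixing time of the unit-rate zero-range process on tori and boxes of every dimension $d\ge2$. We end with three comments.

**The two time scales.** The time $T_1$ is needed to drain the worst pile, and $T_2$ to bring the slowest density mode down to the size of its fluctuations. The first dominates for $d\ge3$. For $d=2$ they are comparable, and they add up because the pile keeps the slowest mode excited until it has drained.

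**Scope.** We have assumed that $P$ is symmetric and that the density stays away from zero and infinity. The identities (2.6) and Proposition A.1 use the uniform stationary measure, so other jump rates would need further arguments.

**Finer asymptotics.** We do not identify the cutoff window or profile. We also do not know whether the hypothesis of Theorem 4.1 can be weakened to $t_{\rm rel}\log V=o(t_{\rm hit})$, which is the condition $T_2=o(T_1)$.

## Appendix A. An entropy inequality for the stationary measure

The proof below writes $\nu$ as a mixture of product measures and splits the entropy accordingly, in the spirit of [BB19]. Its weighted Cauchy–Schwarz step is modelled on the comparison of classical and quantum Fisher information in [BrC94].

**Proposition A.1.** *For all $V\ge2$, all $n\ge1$ and every probability measure $\mu$ on $\Omega_n$,*
$$\mathscr H(\mu)\le8\Big(1+\frac nV\Big)\sum_{\zeta\in\Omega_{n-1}}\operatorname{Ent}_{\zeta+1}\psi_\zeta^2.$$

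*Proof.* By continuity we may assume $f=d\mu/d\nu>0$. Let $(L_x)_{x\in S}$ be independent standard exponential variables with sum $|L|$, and put $p=L/|L|$. Then $|L|$ is independent of $p$, and $\mathbf E|L|^{-1}=1/(V-1)$.

Given $p$, place $n$ particles independently with law $p$. Let $\eta$ be their configuration, and let $\zeta$ be the configuration of the first $n-1$. By the Dirichlet integral, $\eta$ and $\zeta$ are uniform on $\Omega_n$ and $\Omega_{n-1}$, and
$$q:=\mathbf E[p\mid\zeta]=\frac{\zeta+1}{n-1+V}.$$
Write $\chi_x=\sqrt{f(\zeta+\delta_x)}$. Since $|\Omega_n|/|\Omega_{n-1}|=(n-1+V)/n$,
$$\Sigma:=\sum_\zeta\operatorname{Ent}_{\zeta+1}\psi_\zeta^2=n\,\mathbf E\operatorname{Ent}_q\chi^2.$$

With $F=\mathbf E[f(\eta)\mid p]$, the chain rule reads $\mathscr H(\mu)=\mathbf E\operatorname{Ent}(f\mid p)+\operatorname{Ent}F$. Tensorisation over the particles and concavity of $m\mapsto\operatorname{Ent}_m$ bound the first term by $n\,\mathbf E\operatorname{Ent}_p\chi^2\le\Sigma$.

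For the second term, let $F_x=\mathbf E[\chi_x^2\mid p]$. Then $F=\sum_xp_xF_x$ and $\partial F/\partial L_x=n(F_x-F)/|L|$. Each $L_x$ is half the squared norm of a standard Gaussian vector in the plane. The Gaussian log-Sobolev inequality $\operatorname{Ent}F\le\frac12\mathbf E[|\nabla F|^2/F]$ [Gro75] therefore gives
$$\operatorname{Ent}F\le\mathbf E\sum_x\frac{L_x(\partial F/\partial L_x)^2}F=\frac{n^2}{2(V-1)}\,\mathbf E\sum_{x,y}p_xp_y\frac{(F_x-F_y)^2}F.\tag{A.1}$$
Put $\omega_x=(\zeta(x)+1)/(np_x)$. The multinomial formula shows that
$$\mathbf E[\chi_x^2/\omega_x\mid p]=\mathbf E[f(\eta)\mathbf 1_{\{\eta(x)>0\}}\mid p]\le F.$$
As $(\chi_x+\chi_y)^2\le(\omega_x+\omega_y)(\chi_x^2/\omega_x+\chi_y^2/\omega_y)$, Cauchy–Schwarz gives
$$(F_x-F_y)^2\le2F\,\mathbf E\big[(\omega_x+\omega_y)(\chi_x-\chi_y)^2\mid p\big].$$
Insert this into (A.1) and use the symmetry in $x$ and $y$. The result is linear in $p$, so conditioning on $\zeta$ yields
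$$\operatorname{Ent}F\le\frac{2n}{V-1}\,\mathbf E\sum_{x,y}(\zeta(x)+1)\,p_y\,(\chi_x-\chi_y)^2=\frac{4n(n-1+V)}{V-1}\,\mathbf E\operatorname{Var}_q\chi.$$
By (2.3), this is at most $4(1+n/(V-1))\Sigma$. Finally, $5+4n/(V-1)\le8(1+n/V)$. ∎
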